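# Every open 4-manifold has a continuum of smooth structures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Taylor proved that an orientable open 4-manifold satisfying certain finiteness conditions has infinitely many smoothings in each stable isotopy class. We remove all of these hypotheses and replace "infinitely many" by "continuum many". This answers a question of Gompf. The smoothings are distinguished by the exotic $\mathbb R^4$'s they contain, which are detected by Seiberg–Witten invariants modulo primes. The main tool is a symplectic substitute for a 3-handle.

## 1. Introduction

An *open 4-manifold* is a connected, noncompact, second countable topological 4-manifold $X$ without boundary. It need not be orientable. Two smoothings of $X$ are *stably isotopic* if they induce isotopic smoothings of $X\times\mathbb R$. By work of Kirby–Siebenmann and Quinn, $X$ is smoothable, and its stable isotopy classes of smoothings are in bijection with $H^3(X;\mathbb Z/2)$ [FQ, Chapter 8].

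### Previous results

Taylor's main theorem [Tay, Theorem 6.4] gives at least countably infinitely many diffeomorphism types in each stable isotopy class. It assumes that $X$ is orientable, that $\dim H_2(X;\mathbb Z/2)+b_2(X)<\infty$, and that $X$ has an "almost-smooth" exhaustion with $H_3(W_{i+1},W_i;\mathbb Z)=0$. The other principal results are the following.

* Uncountably many smoothings are known for $\mathbb R^4$ (Taubes [Ta1]) and for punctured 4-manifolds (Gompf [G1]). By work of Gompf, Ding and Fang, they are also known when an end satisfies certain conditions of embeddability in $\#n\mathbb{CP}^2$; see [GS, 9.4.24 and 9.4.25].
* Infinitely many are known when $X$ has a collared end (Bižaca–Etnyre [BE], completed by Ganzell; see [G3]). Eli, Hom and Lidman [EHL] recently gave a new proof for the product of a closed 3-manifold with $\mathbb R$.
* Gompf [G3] showed that the interior of a handlebody with handles of index at most 2 has at least two smoothings. It has infinitely many if $H_2\neq0$ or it is not aspherical, and uncountably many if $H_2$ has infinite rank. His methods also cover some manifolds with 3-handles. Bennett [Be] combined them with Taylor's invariant.

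Gompf [G3, Question 1.1] asks whether *every* open 4-manifold has more than one smoothing up to diffeomorphism, infinitely many, or uncountably many. The last part is described as a central open question in [EHL]. To my knowledge, even the first part was open.

### New results

**Theorem A.** *Let $X$ be any open 4-manifold, and fix a stable isotopy class. For each set $S$ of primes there is a smoothing $X_S$ in that class with the following property. If $S\not\subset S'$, then the complement of every compact subset of $X_S$ contains an open set, homeomorphic to $\mathbb R^4$, that has no smooth embedding in $X_{S'}$.*

The manifolds $X_S$ are therefore pairwise nondiffeomorphic, even after compact sets are removed. There are only continuum many countable simplicial complexes, so we obtain:

**Corollary.** *Every stable isotopy class on every open 4-manifold contains exactly $2^{\aleph_0}$ diffeomorphism types of smoothings.*

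The proof uses a relative form of the following theorem.

**Theorem B.** *Every stable isotopy class on an open 4-manifold contains a smoothing for which each relatively compact open subset of the orientation cover embeds, smoothly and preserving orientation, in a closed symplectic 4-manifold with $b^+>1$.*

To prove Theorem B, we replace the 2- and 3-handles of $X$ by pieces that preserve symplectic convexity. We then remove the extra topology with Casson handles. To prove Theorem A, we arrange that the smoothing contains infinitely many tori on which a surgery multiplies Seiberg–Witten invariants by any chosen integer.

Several ideas come from earlier work. The use of Casson handles to evade Stein framing restrictions, and of common refinements to treat both orientations, is due to Gompf [G2, G3]. Our 3-handle is modelled on the fillings with two boundary components of Eliashberg and Thurston [ET]. Other symplectic cobordisms containing 3-handles were constructed by Gay [Ga] and Wendl [Wen]. Lemma 3.3 is in the spirit of Akbulut and Matveyev [AM]. Varying Seiberg–Witten invariants by surgery on null-homologous tori follows Fintushel, Park and Stern [FPS].

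## 2. Conventions and quoted results

A *weak filling* is a compact symplectic 4-manifold $(W,\omega)$ without closed components, together with a positive cooriented contact structure $\xi$ on $\partial W$ such that $\omega|_\xi>0$. Neither $W$ nor $\partial W$ need be connected. The filling is *strong* if $\xi$ is induced by an outward Liouville field defined near $\partial W$.

We use the following standard results.

**(T1)** [F, FQ] A Casson handle is homeomorphic to an open 2-handle rel its attaching region. A compact contractible 4-manifold with boundary $S^3$ is homeomorphic to $B^4$ rel boundary. Untwisted Whitehead doubles of knots are topologically slice. Any two Casson handles have a common refinement, that is, a Casson handle that embeds smoothly in both rel the attaching region [G3, §2].

**(T2)** [FQ, Chapter 8] Two smoothings of a 4-manifold have a difference class in $H^3(\,\cdot\,;\mathbb Z/2)$. It is natural under restriction to open sets, and it vanishes exactly when the smoothings are stably isotopic.

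**(T3)** [TV; GS, §5.7] For every oriented smooth 4-manifold, compact or not, $w_2$ has an integral lift.

**(C1)** [Wei; Ge, §6.2 and Lemma 6.5.2] Weinstein 1- and 2-handles take strong fillings to strong fillings, and weak fillings to weak fillings. A Weinstein 2-handle is attached along a Legendrian knot, with framing one less than the contact framing.

**(C2)** [G2, proof of Theorem 3.1] Along any framed knot in a contact boundary, a kinky handle with sufficiently many positive double points can be attached as a union of Weinstein handles. The construction takes place in a tubular neighbourhood of the knot.

**(C3)** [Gi; Ge, §§2.5 and 4.8] A closed oriented surface $\Sigma$ in a contact 3-manifold can be perturbed to be convex. Its dividing set $\Gamma$ splits it into regions $R_\pm$, and $e(\xi)[\Sigma]=\chi(R_+)-\chi(R_-)$. Any singular foliation divided by $\Gamma$ becomes the characteristic foliation after an isotopy of $\Sigma$ within a given neighbourhood. The characteristic foliation determines the germ of $\xi$ along $\Sigma$.

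**(C4)** [El, Et] A weak filling with connected boundary embeds symplectically in a closed symplectic 4-manifold.

For a closed, connected, oriented smooth 4-manifold $Z$ with $b^+>1$, let $\operatorname{div}(Z)\ge 0$ be the greatest common divisor of the Seiberg–Witten invariants $SW_Z(\mathfrak s)\in\mathbb Z$, taken over all spin$^c$ structures $\mathfrak s$.

**(S1)** If $Z$ is symplectic, then $\operatorname{div}(Z)=1$ [Ta2]. If $Z$ has an $S^2\times S^2$ summand, then $\operatorname{div}(Z)=0$ [GS, §2.4].

**(S2)** [MMS] Let $Z^\circ$ be a compact, connected, oriented 4-manifold with boundary $T^3$ and $b^+>1$. Let $\mathfrak s$ be a spin$^c$ structure on $Z^\circ$ whose first Chern class vanishes on the boundary. For a primitive class $c\in H_1(T^3)$, glue in $T^2\times D^2$ so that $c$ bounds a disc. Then the sum of the Seiberg–Witten invariants of the extensions of $\mathfrak s$ is $\pm\ell_{\mathfrak s}(c)$, where $\ell_{\mathfrak s}\colon H_1(T^3)\to\mathbb Z$ is a homomorphism independent of $c$.

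### Local fillings

Let $W$ be an oriented 4-manifold, possibly noncompact, with a positive cooriented contact structure $\xi$ on its boundary. We call $W$ a *local weak filling* if each compact subset has an open neighbourhood that embeds in a weak filling, preserving orientation and taking boundary to boundary by a contact embedding. *Local strong fillings* are defined in the same way.

An *attachment* glues a compact piece to $W$ along part of a compact set $C\subset\partial W$, called its *support*, and extends $\xi|_{\partial W\setminus C}$ over the new boundary. A *Weinstein attachment* consists of finitely many Weinstein handles.

We will make infinitely many attachments at once, with disjoint, locally finite supports. A compact subset of the result involves only finitely many of them. We can embed a sufficiently large compact part of $W$ in a filling and make these finitely many attachments there. Hence (C1), and Lemma 3.2(ii) below, also hold for local fillings and locally finite families of attachments.

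## 3. Three kinds of attachment

### Surface handles

Let $\Pi$ be a compact, connected, oriented surface with nonempty boundary. A *surface handle* is a copy of $\Pi\times D^2$, attached along $\partial\Pi\times D^2$ to a framed oriented link $L\subset\partial W$.

Suppose that $L$ is Legendrian. Let $\operatorname{tw}(L)$ be the sum, over its components, of the contact framing minus the attaching framing. Suppose also that $W$ is built from Weinstein handles and that $\tau$ trivializes the complex determinant line of $TW$. On $\partial W$ this line is $\xi$, so $L$ has a total rotation number $\operatorname{rot}(L)$.

**Lemma 3.1.** *Suppose that $d=\operatorname{tw}(L)-\chi(\Pi)\ge0$, and let*
$$r\in\{\operatorname{rot}(L)-d,\ \operatorname{rot}(L)-d+2,\ \dots,\ \operatorname{rot}(L)+d\}.$$
*Then the surface handle can be realized by a Weinstein attachment supported near $L$, so that the first Chern class relative to $\tau$ takes the value $r$ on $[\Pi,\partial\Pi]$.*

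*Proof.* Cut $\Pi$ into a disc along $1-\chi(\Pi)$ arcs. This decomposes the surface handle into that many 1-handles and one 2-handle. The 2-handle is attached along the knot obtained from $L$ by an oriented connected sum through each 1-handle.

Use Weinstein 1-handles and Legendrian connected sums. Each sum raises the total twisting by one and preserves the total rotation number. This is the local computation behind the formula $tb(K_1\#K_2)=tb(K_1)+tb(K_2)+1$ of [EH]: in a front diagram, a left cusp and a right cusp are replaced by two parallel strands running over the 1-handle.

The resulting knot has twisting $d+1$. Stabilize it $d$ times, choosing the signs so that its rotation number becomes $r$, and attach a Weinstein 2-handle. The relative Chern number is the rotation number [G2, Proposition 2.3]. ∎

### A substitute for a 3-handle

**Lemma 3.2.** *Let $\Sigma$ be a closed, connected, oriented surface with $\Sigma\times[0,1]\subset\partial W$ and $e(\xi)[\Sigma]=0$. There is an attachment supported in $\Sigma\times(0,1)$, and depending only on the contact structure there, with the following properties.*

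*(i) In the boundary, it replaces $\Sigma\times[0,1]$ by the disjoint union of two compact connected 3-manifolds, bounded by $\Sigma\times\{0\}$ and $\Sigma\times\{1\}$ respectively.*

*(ii) Finitely many such attachments with disjoint supports turn a strong filling into a weak filling.*

*Proof.* **The attaching surface.** Perturb $\Sigma\times\{1/2\}$ to be convex. If its dividing set is disconnected, join two of the components by a Legendrian arc lying on one side of the surface in $\Sigma\times(0,1)$. Tube the surface along a standard neighbourhood of this arc. This is a contact 1-handle attachment, so the new surface is convex and the two dividing curves have been joined [Gi, Oz].

Repeating this gives a connected convex surface $\Sigma'$ with a single dividing curve. It separates the two ends of $\Sigma\times[0,1]$ and is homologous to $\Sigma$. By (C3), its two regions have the same Euler characteristic. Both are therefore diffeomorphic to one surface $R$ with connected boundary.

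**A model near $\Sigma'$.** Choose a 1-form $\beta$ on $R$ with $d\beta>0$ whose Liouville field $\zeta_\beta$ points outward. Choose $h\colon R\to[0,2]$ that vanishes outside a collar of $\partial R$, equals 2 on $\partial R$, and satisfies $\zeta_\beta h>0$ wherever $h>0$. On $R\times\mathbb R_\theta$, put
$$\rho=h+\theta^2,\qquad Q=\{\rho\le1\},\qquad \Sigma_0=\partial Q .$$
On $R\times\mathbb R_\theta\times\mathbb R_s$, consider the Liouville form and Liouville field
$$\Lambda=\beta+\tfrac12(s\,d\theta-\theta\,ds),\qquad \zeta=\zeta_\beta+\tfrac12(s\,\partial_s+\theta\,\partial_\theta).$$
Since $\zeta\rho>0$ where $\rho=1$, the form $\Lambda$ is a contact form on $\Sigma_0\times\mathbb R$.

The form $\beta-\theta\,ds$ has the same differential, and its Liouville field $\zeta_\beta+\theta\partial_\theta$ also points out of $Q\times\mathbb R$. So it is an $s$-invariant contact form on $\Sigma_0\times\mathbb R$. Both forms restrict to $\beta$ on $\Sigma_0\times\{0\}$. Their common characteristic foliation is therefore divided by the curve $\{\theta=0\}$, which splits $\Sigma_0$ into two copies of $R$.

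By (C3), after an isotopy of $\Sigma'$ there are an $\varepsilon>0$ and a contact embedding
$$\varphi\colon(\Sigma_0\times[-2\varepsilon,2\varepsilon],\ \ker\Lambda)\longrightarrow \Sigma\times(0,1)$$
taking $\Sigma_0\times\{0\}$ to $\Sigma'$.

**The piece to be attached.** Cap off $R$ with a punctured torus to obtain a closed surface $\widehat R$, and extend $\beta$ to a 1-form $\widehat\beta$. Choose a smooth map $\widehat R\to T^2$ that collapses $R$ to a point and maps $\widehat R\setminus R$ diffeomorphically onto the complement of that point. Pulling back constant forms gives closed 1-forms $u,v$ that vanish on $R$ and satisfy $v\wedge u>0$ off $R$. Since $d\widehat\beta>0$ on a neighbourhood of $R$, we can scale $u$ so that
$$\Omega=d\widehat\beta+v\wedge u$$
is an area form on $\widehat R$.

For a large number $n$, put $k=\varepsilon/(2n^2)$ and $S^1_k=\mathbb R/(2\pi/k)\mathbb Z$. Give $\widehat R\times S^1_k\times[-\varepsilon,\varepsilon]$ the symplectic form
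$$\omega_0=\Omega+ds\wedge d\theta .$$
The face $s=\pm\varepsilon$ has boundary orientation $\pm d\theta\wedge\Omega$. On this face, define
$$\alpha_\pm=\pm\tfrac\varepsilon2\,d\theta+b_\pm,\qquad b_\pm=\widehat\beta+n\bigl(\cos(k\theta)\,u\pm\sin(k\theta)\,v\bigr).$$
Write $\dot b_\pm=\partial_\theta b_\pm$. Then $\dot b_\pm=O(1/n)$, and
$$\dot b_\pm\wedge(b_\pm-\widehat\beta)=\pm kn^2\,v\wedge u=\pm\tfrac\varepsilon2\, v\wedge u .$$
Because $u$ and $v$ are closed, it follows that
$$\alpha_\pm\wedge d\alpha_\pm=d\theta\wedge\bigl(\pm\tfrac\varepsilon2\,d\widehat\beta+\dot b_\pm\wedge b_\pm\bigr)=\pm\tfrac\varepsilon2\,d\theta\wedge\bigl(\Omega+O(1/n)\bigr).$$
Also $\alpha_\pm\wedge\omega_0=\pm\frac\varepsilon2\,d\theta\wedge\Omega$ on the face. So for large $n$, both $\ker\alpha_+$ and $\ker\alpha_-$ are positive contact structures on which $\omega_0$ is positive.

Take $n$ so large that $(-2,2)$ also embeds in $S^1_k$. Over $R\times(-2,2)$ we have $\omega_0=d\Lambda$ and $\alpha_\pm=\Lambda|_{s=\pm\varepsilon}$. Put
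$$N=(\widehat R\times S^1_k)\setminus\operatorname{int}Q .$$
This is a connected 3-manifold with boundary $\Sigma_0$. Attach $N\times[-\varepsilon,\varepsilon]$ to $W$ along $\Sigma_0\times[-\varepsilon,\varepsilon]$, using $\varphi$.

Near the attaching region, the union is modelled on
$$\{\rho\le1\}\cup\{|s|\le\varepsilon\}.$$
Both $\zeta\rho$ and $\zeta(s^2)$ are positive near its corners. We can therefore round the corners while keeping $\zeta$ outwardly transverse. Then $\xi$, $\ker\Lambda$ and $\ker\alpha_\pm$ fit together into a contact structure on the new boundary. The old boundary has been cut along $\Sigma'$ and capped with two copies of $N$, which proves (i).

**The symplectic form.** Suppose that $(W,\omega)$ is a strong filling, with induced contact form $\alpha$. Write $\varphi^*\alpha=e^f\Lambda$, and choose a constant $C>\max e^f$. Enlarge $W$ inside its completion up to the graph of a nonnegative function that is supported in the image of $\varphi$ and equals $\log C-f$ for $|s|\le3\varepsilon/2$. This does not change $(W,\xi)$ up to diffeomorphism.

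The contact form near the attaching region is now $C\Lambda$. The Liouville flows identify $\omega$ there with $C\,d\Lambda$, so $\omega$ and $C\omega_0$ glue to a symplectic form. This form is positive on the new contact planes: on the two faces by the computation above, and elsewhere because there is an outward Liouville field. The construction is local, which proves (ii). ∎

### Matching two boundaries

The next lemma lets us treat both orientations at once.

**Lemma 3.3.** *Let $N_1,N_2\subset\partial W$ be disjoint compact connected 3-manifolds with connected boundaries, and let $\psi\colon\partial N_1\to\partial N_2$ be an orientation-reversing diffeomorphism. After Weinstein attachments supported in their interiors, $\psi$ extends to an orientation-reversing diffeomorphism between the resulting 3-manifolds.*

*Proof.* By the relative Lickorish–Wallace theorem, surgery on some framed link in $\operatorname{int}N_1$ gives $-N_2$, with the boundaries identified by $\psi$. Make this link Legendrian. We first arrange that each surgery framing equals the contact framing.

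Stabilization lowers the twisting of a component $\gamma$ by one. To raise it by one, use a Weinstein 1-handle to create an $S^1\times S^2$ summand. In this summand, take a Legendrian knot $\kappa$ isotopic to $S^1\times\mathrm{pt}$ and its Legendrian push-off $\kappa'$, both with their contact framings. Replace $\gamma$ by the framed link $(\gamma\#\kappa')\cup\kappa$. Surgery on $\kappa$ turns the summand into $S^3$ and $\kappa'$ into a 0-framed unknot, so the surgered manifold is unchanged. The twisting of $\gamma\#\kappa'$ is one more than that of $\gamma$, and the twisting of $\kappa$ is zero.

After these 1-handles, $-N_2$ is obtained by surgery on a Legendrian link $L$ with its contact framing. Let $L^*\subset N_2$ be the dual link, framed by the meridians of $L$.

Attach Weinstein 2-handles along $n$ Legendrian push-offs of each component of $L$. Topologically, this is $-1/n$ surgery on $L$ with respect to the contact framing. If $(m,l)$ is the meridian–longitude pair of a component, then the pair for its dual in $-N_2$ is $(m^*,l^*)=(l,-m)$. The curve that is killed is
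$$-m+nl=nm^*+l^*.$$
So the result is $+n$ surgery on $L^*$ in $-N_2$. This is the orientation reversal of $-n$ surgery on $L^*$ in $N_2$. For large $n$, the latter surgery is realized by Weinstein 2-handles on a suitably stabilized Legendrian representative of $L^*$. ∎

## 4. Constructing the smoothing

Tildes denote orientation covers. Such a cover has a canonical orientation, which its deck transformation reverses. If $X$ is oriented, then $\widetilde X=X\sqcup -X$.

**Proposition 4.1.** *Let $X$ be a smooth open 4-manifold. Let $M\subset X$ be a locally finite, possibly empty, disjoint union of compact connected smooth 4-dimensional submanifolds. Suppose that each component of $M$*

*(a) lies in an open subset of $X$ homeomorphic to $\mathbb R^4$;*

*(b) has free abelian first homology;*

*(c) is, with each of its two orientations, a Weinstein domain with $c_1=0$.*

*Then there is a stably isotopic smoothing $X'$, equal to the given one near $M$, such that every relatively compact open subset of $\widetilde{X'}$ embeds, preserving orientation, in the interior of a weak filling.*

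*Proof.* Triangulate $X$ with $M$ as a subcomplex. This gives a locally finite handle decomposition relative to a regular neighbourhood of $M$. Let $H_k$ be the union of that neighbourhood and the handles of index at most $k$.

Let $S_j\subset\partial H_2$ be the attaching spheres of the 3-handles. Choose disjoint, locally finite product neighbourhoods $S_j\times[0,4]$, with $S_j=S_j\times\{3\}$. We may assume that they meet the boundary piece $D^2\times S^1$ of each 2-handle in sets $D^2\times(\text{arc})$, the levels being the discs $D^2\times\{z\}$.

**Step 1: replacing the 2-handles.**

By (c) and (C1), $\widetilde H_1$ is a local strong filling, built from Weinstein handles, with $c_1=0$. Choose a trivialization $\tau$ of its determinant line. This determines a spin structure on $\widetilde H_1$, and hence a relative Stiefel–Whitney class
$$w\in H^2(\widetilde H_3,\widetilde H_1;\mathbb Z/2).$$

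We claim that $w$ has an integral lift. By (T3), $w_2(\widetilde X)$ has an integral lift. By (a), this lift vanishes on $\widetilde M$, and therefore on $\widetilde H_1$. Its restriction to $\widetilde H_3$ thus comes from an integral relative class $c'$. Modulo 2, the class $w-c'$ is the coboundary of some $y\in H^1(\widetilde H_1;\mathbb Z/2)$. By (b), the first homology of $\widetilde H_1$ is free, so $y$ has an integral lift. Adding the coboundary of this lift to $c'$ gives an integral lift $c$ of $w$.

The pair $(\widetilde H_3,\widetilde H_1)$ has only 2- and 3-handles. So $c$ is simply an integral cocycle on the oriented 2-handles.

Make the attaching circles in $\partial\widetilde H_1$ Legendrian. Replace each 2-handle $f$ of $H_2$ by a surface handle $F_f\times D^2$ with the same attaching map, where $F_f$ is an orientable surface with one boundary component. Call the result $A_2$.

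If the genus of $F_f$ is large enough, Lemma 3.1 applies to both lifts $\widetilde f$ of this handle. The Chern numbers it provides are congruent to $w(\widetilde f)$ modulo 2, because a spin structure on $S^1\times D^2$ extends over $F_f\times D^2$ exactly when it extends over $D^2\times D^2$. Their range grows in both directions with the genus. We can therefore choose the genus so that each of the two lifts realizes its value $c(\widetilde f)$.

This makes $\widetilde A_2$ a local strong filling. Its contact structure $\xi$ is not required to have any symmetry.

Replacing each disc $D^2\times\{z\}$ by $F_f\times\{z\}$ turns $S_j\times[0,4]$ into a product $\Sigma_j\times[0,4]\subset\partial A_2$. Here $\Sigma_j$ is a closed, connected, orientable surface. For either lift $\widetilde\Sigma_j$, the number $e(\xi)[\widetilde\Sigma_j]$ is the value of $c$ on the cellular boundary of the corresponding 3-handle. Since $c$ is a cocycle,
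$$e(\xi)[\widetilde\Sigma_j]=0 .$$

**Step 2: replacing the 3-handles.**

Apply Lemma 3.2 to both lifts of every $\Sigma_j\times[0,1]$. Each lift of $\Sigma_j\times\{2\}$ now bounds a compact connected 3-manifold in the boundary, containing the lift of $\Sigma_j\times[1,2]$ as a collar.

For each $j$, the deck transformation identifies these two collars, reversing orientation. Apply Lemma 3.3 to the complements of the collars in the two 3-manifolds. We obtain a local weak filling $W\supset\widetilde A_2$ in whose boundary both lifts of $\Sigma_j\times\{2\}$ bound copies of the same compact, connected, orientable 3-manifold $N_j$. The two identifications of $\partial N_j$ with $\Sigma_j$ agree.

Define
$$A=A_2\cup\bigcup_j N_j\times[1,2],$$
where $N_j\times[1,2]$ is attached along $\Sigma_j\times[1,2]$. Let $Y\subset\partial A$ be the open set
$$Y=\Bigl(\partial A_2\setminus\bigcup_j\Sigma_j\times[0,2)\Bigr)\cup\bigcup_jN_j\times\{2\}.$$

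There is an orientation-preserving embedding
$$\widetilde A\hookrightarrow W\quad\text{taking }\widetilde Y\text{ into }\partial W. \tag{1}$$
To see this, add an external collar $N_j\times I$ to $W$ over each copy of $N_j$. This does not change the diffeomorphism type of $W$. The exposed face $(\partial N_j\times I)\cup(N_j\times\{1\})$ is again a copy of $N_j$. A collar of this face in $N_j\times I$ is a copy of $N_j\times[1,2]$ that meets the original $W$ exactly in $\Sigma_j\times[1,2]$. The union of these collars with $\widetilde A_2$ is $\widetilde A$.

**Step 3: recovering $X$.**

We construct a locally finite framed link $\mathcal L\subset Y$ with the following property. If $A^+$ is obtained from $A$ by attaching 2-handles along $\mathcal L$, then there is a smooth embedding
$$e\colon X\hookrightarrow\operatorname{int}A^+\quad\text{with }e(M)\subset\operatorname{int}A. \tag{2}$$

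Consider one surface handle $F\times D^2$, and let $a_i,b_i$ be a standard symplectic system of curves on $F$. The surfaces $\Sigma_j\times\{3\}$ meet $F\times S^1$ in sheets $F\times\{z_1\},\dots,F\times\{z_m\}$, listed in cyclic order. Between each two consecutive points $z_l$, choose a point $z_l'$ such that $F\times\{z_l'\}$ misses every $\Sigma_j\times[0,4]$. Put all the curves
$$a_i\times\{z_l\},\qquad b_i\times\{z'_l\}$$
into $\mathcal L$, framed by the sheets that contain them. Call the corresponding 2-handles *caps*.

Surgery on a curve with its surface framing can be described as follows: cut along the surface, attach a 3-dimensional 2-handle along the curve on each side, and reglue along the compressed surface. So the surgered $F\times S^1$ is a cyclic union of pieces, each consisting of $F\times I$ with 2-handles attached along the $a_i$ at one end and along the $b_i$ at the other. Each piece is a 3-ball. The surgered $F\times S^1$ is therefore diffeomorphic rel boundary to $D^2\times S^1$, with the compressed sheet at $z_l$ going to $D^2\times\{z_l\}$.

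This identifies the boundary of the capped surface handle with $\partial(D^2\times D^2)$. An open collar of that boundary is a copy of $D^2\times D^2$ minus its centre. Doing this for every surface handle gives an embedding
$$H_2\setminus\{\text{centres of the 2-handles}\}\ \hookrightarrow\ A_2\cup\text{caps}.$$
It is the identity on $H_1$ and a diffeomorphism on boundaries. It takes $S_j$ to the sphere obtained by compressing $\Sigma_j\times\{3\}$.

In the boundary of $A\cup\text{caps}$, this sphere bounds
$$(N_j\times\{2\})\ \cup\ (\Sigma_j\times[2,3])\ \cup\ (\text{3-dimensional 2-handles}).$$
These 3-manifolds are compact, connected, orientable and pairwise disjoint. By the Lickorish–Wallace theorem, surgery on a framed link turns each of them into a 3-ball. By general position we can take the link in $\operatorname{int}N_j\times\{2\}$. Add these links to $\mathcal L$. This completes the definition of $\mathcal L$.

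The spheres $S_j$ now bound disjoint 3-balls in $\partial A^+$. Push the interiors of these balls into an external collar of $A^+$ and thicken them. They become 3-handles attached along the $S_j$. Thus $H_3$ minus the centres of the 2-handles embeds in $A^+$ with an open collar added, which we identify with $\operatorname{int}A^+$.

The interior of $H_3$ is diffeomorphic, rel $M$, to $X$ minus the centres of the 4-handles. So we have embedded $X\setminus P$, where $P\subset X\setminus M$ is closed and discrete in $X$.

Choose a locally finite family of disjoint proper rays in $X$, one starting at each point of $P$. Such a family exists because $X$ has an exhaustion by compact sets whose complements have no relatively compact components. By general position the rays can avoid $M$, which has a 2-dimensional spine. The complement of the rays is diffeomorphic to $X$ by a map that is the identity outside their tubular neighbourhoods. This gives (2).

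**Step 4: Casson handles.**

By (1), the lifted link $\widetilde{\mathcal L}$ is a locally finite framed link in $\partial W$. Use (C2) to attach kinky handles along it by Weinstein attachments. Attach further kinky handles along their framed double-point loops in the same way, and continue. We obtain local weak fillings
$$W\subset W_1\subset W_2\subset\cdots .$$
The union $W_\infty=\bigcup_n\operatorname{int}W_n$ is the interior of $W$ with a Casson handle attached along each component of $\widetilde{\mathcal L}$.

Each component of $\mathcal L$ has now been assigned two Casson handles, one for each lift. Attach a common refinement of the two to $A$ along that component, and let $A^C$ be the interior of the result. By (1) and (T1), $\widetilde{A^C}$ embeds in $W_\infty$, preserving orientation. Every compact subset of $W_\infty$ lies in some $\operatorname{int}W_n$. Hence every relatively compact open subset of $\widetilde{A^C}$ embeds in the interior of a weak filling.

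By (T1), there is a homeomorphism $\operatorname{int}A^+\to A^C$ that is the identity on $\operatorname{int}A$. Pull the smoothing of $A^C$ back to $\operatorname{int}A^+$, and then to $X$ by $e$. Call the result $X'$. It has the required embedding property, and it agrees with the original smoothing near $M$.

The two smoothings of $\operatorname{int}A^+$ agree on $\operatorname{int}A$, and $H^3(A^+,A;\mathbb Z/2)=0$. So their difference class vanishes. By naturality (T2), $X'$ is stably isotopic to $X$. ∎

### Passing to closed manifolds

Let $K$ be the positive untwisted Whitehead double of the right-handed trefoil. It is topologically slice, and it has a Legendrian representative with $tb=1$; see [GS, Chapter 11]. Let $D$ be obtained from $B^4$ by attaching a 0-framed 2-handle along $K$ and a $(-2)$-framed 2-handle along a meridian of $K$. Then $D$ is a Weinstein domain with $b^+(D)=1$.

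Call $Z$ a *test manifold* if it is a closed, connected, oriented smooth 4-manifold with $b^+>1$, equipped with an orientation-preserving smooth embedding of $D$.

**Lemma 4.2.** *The interior of any weak filling $W$ embeds, preserving orientation, in $Z\setminus D$ for some symplectic test manifold $Z$.*

*Proof.* Join all boundary components of $W\sqcup D\sqcup D$ by Weinstein 1-handles, and apply (C4). The two copies of $D$ give $b^+\ge2$. ∎

Theorem B follows from Lemma 4.2 and Proposition 4.1 with $M=\varnothing$.

## 5. Multiplying Seiberg–Witten invariants inside a ball

Let $\overline K$ be the mirror image of $K$. Let $V$ be obtained from $B^4$ by attaching 0-framed 2-handles along the split link $K\sqcup\overline K$. Note that $V\cong -V$.

This link is topologically slice, so $V$ with an external collar embeds topologically in $\mathbb R^4$. By Quinn's smoothing theorem, its smooth structure extends over $\mathbb R^4$. This is Gompf's construction of exotic $\mathbb R^4$'s from knots [GS, §9.4]. We obtain a smooth manifold $E_0$, homeomorphic to $\mathbb R^4$, that contains $V$ smoothly.

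Fix a large integer $g$, to be specified in Lemma 5.1. Take a small unknotted torus in $E_0\setminus V$. By finger moves, isotope it to a torus $T$ that misses the 0-handle of $V$ and meets each of the two core discs transversely in $g$ positive and $g$ negative points. The torus $T$ is still unknotted in some smooth 4-ball $\Delta\subset E_0$.

Choose a thin tubular neighbourhood $\nu T=T^2\times D^2\subset\operatorname{int}\Delta$ that meets the cores in normal discs. Let $M_0$ be the union of the 0-handle, $\nu T$, and thin neighbourhoods of the two cores. Then $M_0$ contains a copy of $V$.

Let $\lambda\in H_1(\partial\nu T)$ be the meridian. It generates $\pi_1(\Delta\setminus T)\cong\mathbb Z$. Choose $\delta\in H_1(\partial\nu T)$ that projects to a primitive class on $T$ and is null-homologous in $\Delta\setminus T$. For $t\in\mathbb Z$, remove $\nu T$ and reglue $T^2\times D^2$ so that
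$$\lambda+t\delta$$
bounds a disc. This turns $M_0$, $\Delta$ and $E_0$ into manifolds $M_t$, $\Delta_t$ and $E_t$.

The manifold $\Delta_t$ is simply connected, has Euler characteristic 1, and has boundary $S^3$. So it is contractible. By (T1),
$$\Delta_t\text{ is homeomorphic to }\Delta\text{ rel boundary.} \tag{3}$$
In particular, every $E_t$ is homeomorphic to $\mathbb R^4$.

**Lemma 5.1.** *For large $g$, the manifold $M_1$ satisfies conditions (b) and (c) of Proposition 4.1.*

*Proof.* The manifold $M_1$ is obtained from $B^4\sqcup(T^2\times D^2)$ by attaching two surface handles $\Pi\times D^2$, where $\Pi$ is a disc with $2g$ holes. The outer boundary of $\Pi$ is attached to $J=K$ or $J=\overline K$ with framing 0. The inner boundaries are attached to parallel linear curves in $T^3$, with their translation-invariant framings. Of these curves, $g$ represent $\lambda$ and $g$ represent $-\lambda$.

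Decompose the surface handles as in Lemma 3.1. Their 2-handles are attached along null-homologous curves, so the first homology of $M_1$ is free.

Now fix either orientation of $M_1$. The disc cotangent bundle $D^*T^2$ is a Weinstein domain with $c_1=0$, and its boundary carries the contact structure
$$\ker(\cos\phi\,dx+\sin\phi\,dy).$$
The classes $\lambda+\delta$ and $\lambda$ are part of a basis of $H_1(T^3)$. So we can identify the reglued $T^2\times D^2$ with $D^*T^2$, linearly on the boundary, taking $\lambda+\delta$ to the fibre circle and $\lambda$ to the $y$-circle. By choosing the sign of the third basis vector, we can make this identification preserve orientation.

After an isotopy, the inner attaching curves have the form $\{\phi=0,\ x=\text{const}\}$. These curves are Legendrian, and their contact framing is the translation-invariant one. Their rotation numbers cancel in pairs.

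Choose any Legendrian representative of the outer attaching link in $\partial B^4$. For each surface handle, the total rotation number is $\operatorname{rot}(J)$, and the number $d$ of Lemma 3.1 is
$$d=tb(J)+2g-1 .$$
Since $tb(J)+\operatorname{rot}(J)$ is odd, $d\equiv\operatorname{rot}(J)\pmod 2$. For large $g$ we also have $d\ge|\operatorname{rot}(J)|$, for both handles and both orientations. Lemma 3.1 with $r=0$ then makes $M_1$ a Weinstein domain with $c_1=0$. ∎

A *$t$-block* in a smooth 4-manifold is a topological open embedding of $E_t$ that is a smooth embedding near $M_t$. There is no condition on orientations. We also use the word for the image of the embedding.

Every $t$-block contains a $t$-block that is relatively compact in it: shrink $E_t\approx\mathbb R^4$ radially, fixing a large compact set. By regluing $T^2\times D^2$, we can convert a $t$-block into a $t'$-block for any $t'$, and this operation is reversible. By (3), it changes the smooth structure only inside a closed topological 4-ball.

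**Lemma 5.2.** *Let $Z_1$ be a test manifold containing a 1-block disjoint from $D$. Let $Z_t$ be obtained by converting that block into a $t$-block. Then $Z_t$ is a test manifold, and*
$$\operatorname{div}(Z_t)=|t|\operatorname{div}(Z_1).$$

*Proof.* By (3), $Z_t$ is homeomorphic to $Z_1$, preserving orientation. So it is a test manifold.

We first show that $\operatorname{div}(Z_0)=0$. The complement $Z_0\setminus D$ contains $V$ or $-V$, and hence a correctly oriented copy of the 0-framed trace of $\overline K$. Join its 0-handle to the 0-handle of $D$ by a thin 1-handle. In the boundary of the resulting ball, $K$ and $\overline K$ form a split link.

With suitable string orientations, $K\#\overline K$ is smoothly slice. So this link bounds a smooth annulus in the ball, which we take to be a product in a boundary collar. The annulus and the two core discs form a smooth sphere of square 0.

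The core of the other 2-handle of $D$, together with a meridian disc of $K$ pushed into the collar, forms a sphere of square $-2$. The two spheres meet transversely in one point. Their regular neighbourhood is a punctured $S^2\times S^2$, so $\operatorname{div}(Z_0)=0$ by (S1).

Let $Z^\circ$ be the common exterior of the core tori in the manifolds $Z_t$. Let $\mathcal S$ be the set of spin$^c$ structures on $Z^\circ$ whose first Chern class vanishes on the boundary. For every $t$, restriction gives a bijection $\operatorname{Spin}^c(Z_t)\to\mathcal S$:

* It takes values in $\mathcal S$ because the block is contractible.
* It is surjective because the unique spin$^c$ structure on $T^3$ with $c_1=0$ extends over $T^2\times D^2$.
* It is injective because the kernel of $H^2(Z_t)\to H^2(Z^\circ)$ is generated by the Poincaré dual of the core torus, which is null-homologous in the block.

So each sum in (S2) has just one term. For $\mathfrak s\in\mathcal S$ we obtain
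$$SW_{Z_t}(\mathfrak s)=\pm\bigl(\ell_{\mathfrak s}(\lambda)+t\,\ell_{\mathfrak s}(\delta)\bigr).$$
Setting $t=0$ gives $\ell_{\mathfrak s}(\lambda)=0$. Therefore $SW_{Z_t}(\mathfrak s)=\pm t\,SW_{Z_1}(\mathfrak s)$ for every $\mathfrak s$. ∎

## 6. Proof of Theorem A

**The smoothings.** Choose a smoothing of $X$ in the given stable class. Form its end sum with infinitely many copies of $E_1$, along a locally finite family of disjoint rays. This preserves the homeomorphism type and changes the smoothing only in disjoint half-spaces around the rays [GS, §9.4]. Since $H^3(\mathbb R^4_+,\mathbb R^3;\mathbb Z/2)=0$, it also preserves the stable class.

The new smoothing contains a locally finite sequence of disjoint, relatively compact 1-blocks. Let $M$ be the union of the copies of $M_1$ in these blocks. By Lemma 5.1, we can apply Proposition 4.1 to obtain a smoothing $X'$. The smoothing has not changed near $M$, so the same sets are 1-blocks in $X'$.

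Let $S$ be a set of primes. Choose a sequence $t_1,t_2,\dots$ in $S\cup\{1\}$ that takes every value in this set infinitely often. Define $X_S$ by converting the $i$-th block of $X'$ into a $t_i$-block, for every $i$.

By (3), $X_S$ is a smoothing of $X$ that agrees with $X'$ outside a locally finite disjoint union of closed topological balls. Since $H^3(B^4,S^3;\mathbb Z/2)=0$, it lies in the given stable class.

**Claim.** *A prime $p$ belongs to $S$ if and only if $X_S$ contains a $p$-block.*

If $p\in S$, then $X_S$ contains a $p$-block by construction.

Conversely, suppose that $X_S$ contains a $p$-block. After shrinking, we may assume that it is relatively compact. It is simply connected, so it lifts to a relatively compact $p$-block $U\subset\widetilde{X_S}$.

The set $U$ meets only finitely many lifts of the blocks used to define $X_S$. Let $L$ be the union of $U$ with those lifts, and let $s_1,\dots,s_m\in S\cup\{1\}$ be their parameters. Converting them back into 1-blocks turns $L$ into a relatively compact open subset $L'\subset\widetilde{X'}$.

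By Proposition 4.1 and Lemma 4.2, $L'$ embeds in $Z'\setminus D$ for a symplectic test manifold $Z'$. By (S1), $\operatorname{div}(Z')=1$. Now redo the $m$ conversions inside $Z'$, one at a time. This gives a test manifold $Z$ with $L\subset Z\setminus D$, and Lemma 5.2 gives
$$\operatorname{div}(Z)=s_1s_2\cdots s_m .$$

On the other hand, $Z\setminus D$ contains the $p$-block $U$. Convert $U$ into a 1-block, and call the resulting test manifold $Z''$. By Lemma 5.2 again,
$$\operatorname{div}(Z)=p\,\operatorname{div}(Z'').$$
So $p$ divides $s_1\cdots s_m$, and hence $p\in S$. This proves the claim.

**Conclusion.** Suppose that $p\in S\setminus S'$. The complement of any compact subset of $X_S$ contains one of the infinitely many $p$-blocks used in its construction. This block is an open set homeomorphic to $\mathbb R^4$. A smooth embedding of it in $X_{S'}$ would give a $p$-block in $X_{S'}$, contradicting the claim. ∎
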